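\documentclass[11pt]{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}

\title[Nikodym Sets]{Nikodym Sets:\\ Accessibility by Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost no point of a plane set can be reached from the complement by a cone, whereas Nikodym constructed a set of positive area all of whose points can be reached by a segment. We settle the intermediate case of H\"older cusps: the accessible points form a null set, for every H\"older exponent and with no restriction on the directions. This holds under an integral condition on the aperture of the cusp, and fails for the aperture $\exp(-\log^{a}(1/t))$ when $a>2$. The proof shows that the logarithm in C\'ordoba's bound for the Nikodym maximal function disappears when averages over many scales share one direction. We also show that the analogous statement for cusps around lines in all dimensions would imply the Kakeya conjecture for upper Minkowski dimension.
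\end{abstract}

\keywords{Nikodym set; H\"older cusp; Maximal function; Differentiation of integrals}
\subjclass[2020]{28A75; 42B25; 28A15}

\maketitle

\section{Introduction and Main Result}

Let $\psi:(0,1]\to(0,1/2]$ be continuous and nondecreasing; we call such a function an \emph{aperture}. Given $x\in\R^{2}$, a unit vector $e$ and $r\in(0,1]$, the \emph{cusp} with tip~$x$, direction~$e$ and length~$r$ is the open set
\begin{equation}\label{eq:cusp}
  \Gamma_{\psi}(x,e,r):=\big\{x+te+se^{\perp}:\ 0<t<r,\ |s|<t\psi(t)\big\}.
\end{equation}
A point $x$ of a set $E\subset\R^{2}$ is \emph{$\psi$-accessible} if some cusp $\Gamma_{\psi}(x,e,r)$ is disjoint from~$E$. The set~$E$ is \emph{uniformly $\psi$-accessible} if this holds for all $x\in E$ with a common length~$r$. In both cases the direction may depend on the point in an arbitrary way. The main examples are the \emph{H\"older cusps},
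\begin{equation}\label{eq:holder}
  \psi(t)=c\,t^{1/\alpha-1},\qquad 0<\alpha\le1,\quad 0<c\le1/2.
\end{equation}
We write $|E|$ for Lebesgue measure and $E_{\rho}$ for the open $\rho$-neighborhood of~$E$.

Two extreme cases are classical. If $\psi$ is constant, the cusp is a cone and the accessible points form a null set by Lebesgue's density theorem. If the cusp degenerates to a segment, the opposite is true: answering a question of Banach, Nikodym~\cite{Nikodym.27} found a subset of full measure in the unit square such that each of its points lies on a line which meets the set nowhere else. We ask how much the segments in such an example can be thickened, and in particular whether a set of positive area can be accessible by H\"older cusps.

For $\alpha>1/2$, a covering argument rules this out. Indeed, let $E$ be bounded and uniformly accessible, and sort its points into $O(\rho^{\alpha-1})$ classes whose directions agree up to $\rho^{1-\alpha}$. The $\rho$-neighborhood of each class has area $O(\rho^{\alpha})$, so that $|E_{\rho}|=O(\rho^{2\alpha-1})$. This says nothing for $\alpha\le1/2$, and as far as we know the question has been open in that range. Our main result answers it for all exponents. It also shows that the answer changes for cusps that are thinner by only a power of the logarithm in the exponent.

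\begin{theorem}\label{thm:main}
Let $\psi$ be an aperture.
\begin{itemize}
\item[(a)] Suppose that
\begin{equation}\label{eq:integral}
  \int_{0}^{1}\frac{dt}{t\log(1/\psi(t))}=\infty.
\end{equation}
Then the $\psi$-accessible points of any set $E\subset\R^{2}$ form a null set.
\item[(b)] If $\psi$ is given by~\eqref{eq:holder} and $E$ is bounded and uniformly $\psi$-accessible, then $|E_{\rho}|=O\big((\log(1/\rho))^{-\kappa}\big)$ as $\rho\to0$, where $\kappa>0$ depends only on~$\alpha$.
\item[(c)] Suppose that $\psi(t)\le\exp(-\log^{a}(1/t))$ for some $a>2$ and all small~$t$. Then $[0,1]^{2}$ contains compact, uniformly $\psi$-accessible sets of measure arbitrarily close to one.
\end{itemize}
In particular, the points of a plane set that are accessible by some H\"older cusp form a null set, even if $\alpha$ and $c$ vary with the point.
\end{theorem}

As an application, let $\Omega\subset\R^{2}$ be open and suppose that each boundary point is the tip of a H\"older cusp contained in~$\Omega$. Then $|\partial\Omega|=0$. This is clear under the usual uniform cusp property, where one direction serves all nearby points and the boundary is locally a H\"older graph (see \cite[Section~2]{Rainer.21}). Theorem~\ref{thm:main} removes the assumption on the directions.

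The theorem is not a consequence of porosity. If $F$ is a Cantor set with gaps of relative size $(k+1)^{-2}$ in generation~$k$, then $F\times\R$ has positive measure, although its complement contains a disk of radius comparable to $t/\log^{2}(1/t)$ within distance~$t$ of each of its points. These holes are much larger than the ones provided by a H\"older cusp. What matters is that the holes in a cusp are aligned across scales.

The closest earlier result is C\'ordoba's $L^{2}$ estimate~\cite{Cordoba.77} for the Nikodym maximal function. Applied to the parts of the H\"older cusps at distance about $2^{-k}$ from their tips, it shows that these parts cover an area of at least a constant times $|E|/k$. That bound is sharp for a single scale and tends to zero, so it is compatible with $|E|>0$. The difficulty is that the parts belonging to different scales could all lie in the same small set. We exclude this in Proposition~\ref{pr:maximal}, which bounds a weighted mean over many scales without any logarithmic loss. The reason is that two lines cross only once, so that the overlap responsible for the logarithm can be charged to a single scale. Apart from this observation, the proof follows C\'ordoba's method, with the ordering of rectangles by size that is familiar from $TT^{*}$ arguments such as~\cite{Wainger.79}. The construction for~(c) adapts the digit description of Perron trees in~\cite{Keich.99} and combines it with greedy expansions as in~\cite{Renyi.57}.

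Nikodym's example has been examined from several other angles. Davies~\cite{Davies.52} showed that each point can have continuum many lines of access, while D\k{a}browski, Goering and Orponen~\cite{DabrowskiGoeringOrponen.24} proved that for a Borel set of full dimension these lines cannot form a family of dimension $s>0$ at every point. Lines are replaced by hyperplanes in~\cite{Falconer.86} and by plane curves in~\cite{ChangEtAl.26}. See also~\cite{OrponenRoy.26} for restricted sets of directions, \cite{Altaf.26} for neighborhoods of truncated Nikodym sets, and~\cite{Guzman.75} for the connection with differentiation of integrals.

Two questions are left open. First, for apertures of the form $\frac12\exp(-\log^{a}(1/t))$, Theorem~\ref{thm:main} decides the cases $a\le1$ and $a>2$, but not $1<a\le2$. Second, our method extends to $\R^{d}$ for cusps that are thin in one direction, but not for cusps around a line. We show that the latter extension, in all dimensions, would imply the Kakeya conjecture for upper Minkowski dimension.

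Section~\ref{se:aux} contains the maximal inequality and a counting lemma, from which Theorem~\ref{thm:main} is derived in Section~\ref{se:proof}. Section~\ref{se:diff} gives a differentiation theorem in~$\R^{d}$ that holds for all directions at once, and Section~\ref{se:kakeya} treats the link with the Kakeya conjecture.

\section{Auxiliary Results}\label{se:aux}

With a view to Section~\ref{se:diff}, we work in $\R^{d}$ with $d\ge2$. In this section, $C$ denotes constants that depend only on~$d$. Fix a nonincreasing sequence $(\delta_{k})_{k\ge0}$ in $(0,1/2]$ and set
\begin{equation}\label{eq:parameters}
  \ell_{k}:=2^{-k},\qquad h_{k}:=\ell_{k}\delta_{k},\qquad w_{k}:=\frac{1}{\log_{2}(1/\delta_{k})}.
\end{equation}
All three sequences are nonincreasing. For a unit vector $\nu$, consider the plate
\[
  P_{k}(\nu):=\{z+s\nu:\ z\perp\nu,\ |z|\le\ell_{k},\ |s|\le h_{k}\}.
\]
Its volume $|P_{k}|$ is a constant multiple of $\ell_{k}^{d-1}h_{k}$, and $p_{k,\nu}:=\1_{P_{k}(\nu)}/|P_{k}|$ is a probability density.

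The first lemma is the source of the gain. Consider the plates of all sizes with a given center and normal, and a larger plate that stays away from this center. The sum of their relative overlaps with the larger plate obeys the same bound as a single term.

\begin{lemma}\label{le:crossing}
Let $\nu,\nu'$ be unit vectors, $k\ge0$, and let $y\in\R^{d}$ satisfy $|y\cdot\nu|\ge4h_{k}$. Then
\[
  \sum_{j\ge k}\int_{P_{k}(\nu)}p_{j,\nu'}(u-y)\,du\le\frac{Ch_{k}}{|y\cdot\nu|}.
\]
\end{lemma}

\begin{proof}
The $j$-th term is the probability that $y+Z+S\nu'\in P_{k}(\nu)$, where $Z$ is uniform on the ball of radius $\ell_{j}$ in the hyperplane orthogonal to $\nu'$ and $|S|\le h_{j}\le h_{k}$. This event implies
\begin{equation}\label{eq:event}
  |y\cdot\nu+Z\cdot\nu|\le2h_{k}.
\end{equation}
Let $\beta$ be the length of the projection of $\nu$ onto that hyperplane. As $|Z\cdot\nu|\le\beta\ell_{j}$, the event~\eqref{eq:event} is empty unless $\beta\ell_{j}\ge|y\cdot\nu|/2$. In the latter case $Z\cdot\nu$ has a density bounded by $C/(\beta\ell_{j})$, so that~\eqref{eq:event} has probability at most $Ch_{k}/(\beta\ell_{j})$. Summing this geometric sequence over those $j$ with $\beta\ell_{j}\ge|y\cdot\nu|/2$ gives the claim.
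\end{proof}

For integers $0\le m\le N$, write $W=W_{m,N}:=\sum_{k=m}^{N}w_{k}$.

\begin{lemma}\label{le:energy}
Let $A\subset\R^{d}$ have finite measure and let $x\mapsto\nu(x)$ be a measurable field of unit vectors on~$A$. Then
\[
  F(u):=\sum_{k=m}^{N}w_{k}\int_{A}p_{k,\nu(x)}(u-x)\,dx
\]
satisfies $\|F\|_{2}^{2}\le CW(W+1)|A|$.
\end{lemma}

\begin{proof}
Expanding the square and using the symmetry in the two indices,
\begin{equation}\label{eq:expand}
  \|F\|_{2}^{2}\le2\sum_{k=m}^{N}w_{k}\int_{A}\int_{A}I_{k}(x,x')\,dx'\,dx,
\end{equation}
where
\[
  I_{k}(x,x'):=\frac{1}{|P_{k}|}\sum_{j=k}^{N}w_{j}\int_{P_{k}(\nu(x))}p_{j,\nu(x')}\big(u-(x'-x)\big)\,du.
\]
Fix $k$ and $x$, and set $\rho:=|(x'-x)\cdot\nu(x)|$. Note that $I_{k}(x,x')=0$ unless $|x'-x|\le3\ell_{k}$. Each integral in the definition of $I_{k}$ is at most one, hence $I_{k}\le W/|P_{k}|$. If $\rho\ge4h_{k}$, then $w_{j}\le w_{k}$ and Lemma~\ref{le:crossing} yield the bound $I_{k}\le Cw_{k}h_{k}/(\rho|P_{k}|)$, whatever the value of $\nu(x')$. Therefore,
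\begin{align*}
  \int_{A}I_{k}(x,x')\,dx'
  &\le\frac{C\ell_{k}^{d-1}}{|P_{k}|}\bigg(h_{k}W+w_{k}h_{k}\int_{4h_{k}}^{3\ell_{k}}\frac{d\rho}{\rho}\bigg)\\
  &\le C\big(W+w_{k}\log(1/\delta_{k})\big)\le C(W+1),
\end{align*}
the last step by the choice of $w_{k}$. It remains to insert this into~\eqref{eq:expand}.
\end{proof}

We now introduce the maximal function
\[
  \M_{m,N}f(x):=\sup_{|\nu|=1}\ \frac{1}{W}\sum_{k=m}^{N}\frac{w_{k}}{|P_{k}|}\int_{x+P_{k}(\nu)}|f(u)|\,du.
\]
It is essential that the supremum stands outside the sum.

\begin{proposition}\label{pr:maximal}
For all $f\in L^{2}(\R^{d})$ and $\lambda>0$,
\begin{equation}\label{eq:maximal}
  |\{\M_{m,N}f>\lambda\}|\le C\Big(1+\frac{1}{W}\Big)\frac{\|f\|_{2}^{2}}{\lambda^{2}}.
\end{equation}
\end{proposition}

\begin{proof}
The expression under the supremum is continuous in $(x,\nu)$, so the supremum can be restricted to a countable dense set. Given $A\subset\{\M_{m,N}f>\lambda\}$ of finite measure, we can thus choose $\nu(x)$ measurably such that the expression exceeds $\lambda$ for all $x\in A$. Integration over~$A$ and Lemma~\ref{le:energy} give
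\[
  \lambda W|A|\le\int F|f|\le C\sqrt{W(W+1)|A|}\,\|f\|_{2},
\]
and~\eqref{eq:maximal} follows.
\end{proof}

\begin{remark}
For $m=N$ we have $1/W=\log_{2}(1/\delta_{m})$, and~\eqref{eq:maximal} is the weak-type form of C\'ordoba's estimate. If $\delta_{k}=2^{-qk}$ for $k\ge1$ and $N=2m$, then $W\ge1/(2q)$ and the bound is independent of~$m$, although the plates become arbitrarily eccentric.
\end{remark}

The last lemma is needed only for Theorem~\ref{thm:main}\,(c). It is a version of the standard count of greedy expansions; cf.~\cite{Renyi.57}.

\begin{lemma}\label{le:words}
Let $g_{0},\dots,g_{n}>0$ satisfy $g_{j+1}\le\frac23g_{j}$. There are at most $7g_{0}/g_{n}$ words $(\eps_{0},\dots,\eps_{n})\in\{0,1\}^{n+1}$ such that
\begin{equation}\label{eq:admissible}
  \sum_{j<i\le n}\eps_{i}g_{i}<g_{j}\quad\text{for all}\quad 0\le j\le n.
\end{equation}
\end{lemma}

\begin{proof}
Call $\sum_{i}\eps_{i}g_{i}$ the value of a word. By~\eqref{eq:admissible}, it is less than $2g_{0}$. Consider two different words whose last digit~$1$ is in position~$j$, and let $i<j$ be the first position where they differ. The positions from $i$ onward contribute less than $g_{i}$ to the word with $\eps_{i}=0$, and at least $g_{i}+g_{j}$ to the other one. Hence the values of such words are $g_{j}$-separated points of $[g_{j},2g_{0})$, and there are at most $2g_{0}/g_{j}$ of them. Including the zero word, the total is at most $1+2g_{0}\sum_{j}1/g_{j}\le1+6g_{0}/g_{n}$.
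\end{proof}

\section{Proof of the Main Result}\label{se:proof}

Step~1 below compares two neighborhoods of a uniformly accessible set, and Steps~2 and~3 deduce (a) and (b) from that comparison. Steps~4--6 are independent of the first three and contain the construction for~(c).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the notation of Section~\ref{se:aux} with $d=2$ and
\begin{equation}\label{eq:deltaChoice}
  \delta_{k}:=\psi(2^{-k-1})/8\le1/16.
\end{equation}
As $\psi$ is monotone and bounded by $1/2$, condition~\eqref{eq:integral} is equivalent to $\sum_{k}w_{k}=\infty$.

\medskip
\textit{Step 1.} Let $E$ be bounded and uniformly $\psi$-accessible with length~$r$, and let $m\le N$ with $2^{1-m}\le r$. We claim that, for an absolute constant $C_{0}$,
\begin{equation}\label{eq:decay}
  |E_{h_{N}}|\le(1-\eta)\,|E_{2^{1-m}}|,\qquad\text{where}\quad\eta:=\frac{1}{1+C_{0}(1+1/W_{m,N})}.
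\end{equation}
Write $V:=E_{h_{N}}$ and $U:=E_{2^{1-m}}$, so that $V\subset U$. Given $z\in V$, pick $x\in E$ with $|z-x|<h_{N}$ and a direction $e$ such that $\Gamma_{\psi}(x,e,r)$ misses~$E$. For $m\le k\le N$, the rectangle
\[
  Q_{k}:=\big\{z+te+se^{\perp}:\ \tfrac34\ell_{k}\le t\le\ell_{k},\ |s|\le h_{k}\big\}
\]
is contained in $U$ and occupies one eighth of $z+P_{k}(e^{\perp})$. Since $h_{N}\le h_{k}\le\ell_{k}/16$, any point within distance $h_{N}$ of $Q_{k}$ has the form $x+te+se^{\perp}$ with
\[
  \ell_{k}/2\le t<2\ell_{k}\le r,\qquad |s|\le3h_{k}<(\ell_{k}/2)\,\psi(\ell_{k}/2)\le t\psi(t).
\]
Such a point lies in the cusp and hence not in~$E$. This shows $Q_{k}\subset U\setminus V$ for all $m\le k\le N$, and we conclude that $\M_{m,N}\1_{U\setminus V}\ge1/8$ on~$V$. Proposition~\ref{pr:maximal} now yields $|V|\le C_{0}(1+1/W)(|U|-|V|)$, which is~\eqref{eq:decay}.

\medskip
\textit{Step 2.} We prove (a). Suppose first that $E$ is as in Step~1. For each large~$m$, \eqref{eq:integral} allows us to choose $N$ with $W_{m,N}\ge1$. Then~\eqref{eq:decay} shows that the closure satisfies $|\overline{E}|\le(1-\eta_{0})|E_{2^{1-m}}|$ with $\eta_{0}:=1/(1+2C_{0})$. As $m\to\infty$, we have $|E_{2^{1-m}}|\to|\overline{E}|<\infty$, and it follows that $|\overline{E}|=0$.

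For general $E$, the points $x\in E$ with $|x|\le j$ that are accessible by a cusp of length $1/j$ form a bounded, uniformly accessible set. Taking the union over $j\ge1$ gives~(a). The last assertion of the theorem follows as well, because every H\"older cusp contains a shorter cusp with the same tip and one of the countably many apertures $t^{j}/2$, each of which satisfies~\eqref{eq:integral}.

\medskip
\textit{Step 3.} In the setting of (b), we have $\log_{2}(1/\delta_{k})\le k/\alpha$ for large~$k$. Taking $N=2m$ with $m$ large, we get $W_{m,N}\ge\alpha/2$ and $h_{N}\ge2^{-4m/\alpha}\ge(2^{1-m})^{q}$, where $q:=\lceil8/\alpha\rceil$. Thus~\eqref{eq:decay} provides $\eta>0$, depending only on $\alpha$, such that
\[
  |E_{\rho^{q}}|\le(1-\eta)|E_{\rho}|
\]
whenever $\rho$ is a sufficiently small power of two. Iterating this inequality and using the monotonicity of $\rho\mapsto|E_{\rho}|$, we obtain (b) with $\kappa=-\log(1-\eta)/\log q$.

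\medskip
\textit{Step 4.} Turning to (c), we assign a line to every point of the unit square. Fix $\gamma\in(1,a-1)$ and a constant $b\ge8$, and set
\[
  b_{k}:=\lceil b(k+1)^{\gamma}\rceil,\qquad n_{k}:=\sum_{i<k}b_{i},\qquad\theta:=2/3.
\]
Let $x=(x_{1},x_{2})\in[0,1]^{2}$. For $k\ge0$, define $\sigma_{k}:=2^{-k}\lceil2^{k}x_{1}\rceil$ and $u_{k}:=\sigma_{k}+2^{-k}$. Then
\begin{equation}\label{eq:uk}
  2^{-k}\le u_{k}-x_{1}<2^{1-k},\qquad 2^{-k-1}\le u_{k}-u_{k+1}\le2^{-k}.
\end{equation}
Divide each interval $[u_{k+1},u_{k}]$ into $b_{k}$ equal parts and list all endpoints as $c_{0}>c_{1}>\cdots$, so that $c_{n_{k}}=u_{k}$ and $c_{j}\downarrow x_{1}$. Observe that $c_{0},\dots,c_{n_{k+1}}$ depend on $x$ only through $\sigma_{k+1}$, and that
\begin{equation}\label{eq:steps}
  c_{j}-c_{j+1}\le2^{-k}/b_{k}\quad\text{for all}\quad j\ge n_{k}.
\end{equation}
Consider the affine functions
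\[
  g_{j}(u):=\theta^{j}(c_{j}-u).
\]
For $n_{k}\le j<n_{k+1}$, \eqref{eq:uk} and~\eqref{eq:steps} give $(c_{j+1}-x_{1})/(c_{j}-x_{1})\ge1-2/b_{k}\ge3/4$. Hence $g_{j}(x_{1})\le2g_{j+1}(x_{1})$ for all~$j$, and moreover $g_{0}(x_{1})\ge1$.

We expand $x_{2}$ greedily. Starting from $y_{0}:=x_{2}$, let $\eps_{j}:=1$ if $y_{j}\ge g_{j}(x_{1})$ and $\eps_{j}:=0$ otherwise, and put $y_{j+1}:=y_{j}-\eps_{j}g_{j}(x_{1})$. By induction, $0\le y_{j}<2g_{j}(x_{1})$ and $y_{j+1}<g_{j}(x_{1})$. As $g_{j}(x_{1})\to0$, it follows that
\begin{equation}\label{eq:greedy}
  x_{2}=\sum_{j\ge0}\eps_{j}g_{j}(x_{1})\qquad\text{and}\qquad\sum_{i>j}\eps_{i}g_{i}(x_{1})<g_{j}(x_{1})\quad\text{for all }j.
\end{equation}
The graph of $L_{x}(u):=\sum_{j}\eps_{j}g_{j}(u)$ is therefore a line through $x$, with slope in $[-3,0]$. We thicken it by setting
\[
  T_{k}(x):=\big\{(u,v):\ u_{k+1}\le u\le u_{k},\ |v-L_{x}(u)|\le\tau_{k}\big\},\qquad\tau_{k}:=\theta^{n_{k+1}}2^{-k}/b_{k}.
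\]

\medskip
\textit{Step 5.} We show that each vertical section of $\bigcup_{x}T_{k}(x)$ can be covered by intervals of total length at most $1200/b_{k}$. Fix $u\in\R$ and consider those $x$ for which $u_{k+1}\le u\le u_{k}$. By~\eqref{eq:uk}, the number $\sigma:=\sigma_{k+1}$ is then a multiple of $2^{-k-1}$ in $(u-2^{1-k},u-2^{-k-1}]$, which leaves three possible values. Fix one of them. This determines $c_{0},\dots,c_{n_{k+1}}$, and we can fix an index $n_{k}\le n<n_{k+1}$ with $c_{n+1}\le u\le c_{n}$.

For $j>n$, \eqref{eq:steps} gives $|c_{j}-u|\le(j-n)2^{-k}/b_{k}$. Using $\sum_{i\ge1}i\theta^{i}=6$, we see that $(u,v)\in T_{k}(x)$ implies
\begin{equation}\label{eq:section}
  \Big|v-\sum_{j\le n}\eps_{j}g_{j}(u)\Big|\le\tau_{k}+6\,\theta^{n}2^{-k}/b_{k}\le7\,\theta^{n}2^{-k}/b_{k}.
\end{equation}
It remains to count the words $(\eps_{0},\dots,\eps_{n})$ that can occur. For $j<i\le n$, the ratio $g_{i}/g_{j}$ is positive and decreasing on $(-\infty,c_{n})$. Since $x_{1}\le\sigma<c_{n}$, the inequalities in~\eqref{eq:greedy} imply that every such word satisfies~\eqref{eq:admissible} for the numbers $g_{0}(\sigma),\dots,g_{n}(\sigma)$, which no longer depend on~$x$. We have $g_{0}(\sigma)<2$ and $g_{n}(\sigma)\ge\theta^{n}2^{-k-1}$, so Lemma~\ref{le:words} bounds the number of words by $28\cdot2^{k}\theta^{-n}$. In view of~\eqref{eq:section}, the section is covered by intervals of total length at most $3\cdot28\cdot14/b_{k}\le1200/b_{k}$.

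\medskip
\textit{Step 6.} Let $e(x)$ be the unit vector along the graph of $L_{x}$ that points to the right; its first coordinate is at least $1/\sqrt{10}$. Consider a point $(u,v)=x+te(x)+se(x)^{\perp}$ with $|s|<t\psi(t)$ and $t$ small. Then
\[
  t/4\le u-x_{1}\le2t,\qquad|v-L_{x}(u)|\le4t\psi(t).
\]
Choose $k$ with $u_{k+1}\le u\le u_{k}$. By~\eqref{eq:uk} we have $2^{-k-2}\le t\le2^{3-k}$, so that $k$ is large and
\[
  4t\psi(t)\le2^{5-k}\exp\big(-((k-3)\log2)^{a}\big)\le\tau_{k},
\]
because $n_{k+1}=O(k^{\gamma+1})$ and $\gamma+1<a$. Hence there is $r>0$, independent of~$x$, such that $\Gamma_{\psi}(x,e(x),r)\subset\bigcup_{k}T_{k}(x)$.

Let $G$ be the union of these cusps over all $x\in[0,1]^{2}$. Then $G$ is open, and $E:=[0,1]^{2}\setminus G$ is compact and uniformly $\psi$-accessible. By Step~5 and Fubini's theorem,
\[
  |E|\ge1-1200\sum_{k\ge0}\frac{1}{b_{k}}\ge1-\frac{1200}{b}\sum_{k\ge1}k^{-\gamma}.
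\]
As $b$ can be arbitrarily large, the proof is complete.
\end{proof}

\section{A Differentiation Theorem}\label{se:diff}

Thin rectangles with arbitrary orientation do not differentiate even indicator functions; see~\cite{Guzman.75}. The next result shows what survives when the orientation is the same at all scales: almost every point is a Lebesgue point along a subsequence of scales, and the exceptional set does not depend on the orientation. We return to the general setting of Section~\ref{se:aux}.

\begin{theorem}\label{thm:diff}
Suppose that $\sum_{k}1/\log(1/\delta_{k})=\infty$, and let $f\in L^{2}_{\mathrm{loc}}(\R^{d})$. There is a null set outside of which
\[
  \liminf_{k\to\infty}\frac{1}{|P_{k}|}\int_{x+P_{k}(\nu)}|f(u)-f(x)|\,du=0\quad\text{for all unit vectors }\nu.
\]
\end{theorem}

\begin{proof}
The statement is local, so we may assume $f\in L^{2}(\R^{d})$. For $i\ge1$, choose a continuous function $f_{i}$ with compact support and $\|f-f_{i}\|_{2}\le4^{-i}$. Next, choose $m_{i}\ge i$ such that $|f_{i}(u)-f_{i}(x)|\le2^{-i}$ whenever $|u-x|\le2^{1-m_{i}}$, and then $N_{i}$ such that $W_{m_{i},N_{i}}\ge1$. By Proposition~\ref{pr:maximal}, Chebyshev's inequality and the Borel--Cantelli lemma, almost every $x$ satisfies
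\[
  \M_{m_{i},N_{i}}(f-f_{i})(x)\le2^{-i}\quad\text{and}\quad|f(x)-f_{i}(x)|\le2^{-i}
\]
for all large~$i$. For such $x$ and $i$, and for any $\nu$, the weighted mean over $m_{i}\le k\le N_{i}$ of the averages in the theorem is at most $3\cdot2^{-i}$. At least one of these averages obeys the same bound.
\end{proof}

Given orthogonal unit vectors $e,\nu\in\R^{d}$, we call
\[
  \big\{x+te+s\nu+z:\ 0<t<r,\ |s|<t\psi(t),\ z\perp e,\ z\perp\nu,\ |z|<t\big\}
\]
a \emph{$\psi$-blade} with tip~$x$. For $d=2$, this is the cusp~\eqref{eq:cusp}. Falconer~\cite{Falconer.86} constructed Nikodym sets for hyperplanes in every dimension. The following shows that no sector of those hyperplanes can be thickened at a H\"older rate.

\begin{corollary}\label{co:blades}
Let $\psi$ satisfy~\eqref{eq:integral} and let $E\subset\R^{d}$. The points of $E$ that are tips of $\psi$-blades disjoint from $E$ form a null set.
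\end{corollary}

\begin{proof}
Let $G$ be the union of all $\psi$-blades that miss $E$, an open set, and define $\delta_{k}$ by~\eqref{eq:deltaChoice}. Suppose that $x\in E$ is the tip of such a blade. For large $k$, the points $x+te+s\nu+z$ with $\ell_{k}/2\le t\le3\ell_{k}/4$, $|s|\le h_{k}$ and $|z|<\ell_{k}/2$ belong to the blade and fill a fixed proportion of $x+P_{k}(\nu)$. As $x\notin G$, it follows that $x$ lies in the exceptional set of Theorem~\ref{thm:diff} for $f=\1_{G}$.
\end{proof}

Taking products with $[0,1]^{d-2}$ shows that the examples of Theorem~\ref{thm:main}\,(c) also carry over to blades.

\section{Relation to the Kakeya Conjecture}\label{se:kakeya}

The other natural generalization of a H\"older cusp to $\R^{d}$ is a \emph{needle}
\[
  \{x+te+z:\ 0<t<r,\ z\perp e,\ |z|<t^{q}\},\qquad q\ge1.
\]
We do not know whether Theorem~\ref{thm:main}\,(a) holds for needles when $d\ge3$, and this section indicates why the question may be hard. Recall that a Besicovitch set is a compact subset of $\R^{n}$ containing a unit segment in every direction. The Kakeya conjecture for upper Minkowski dimension asserts that any such set has dimension~$n$. It holds for $n=2$ by~\cite{Cordoba.77} and for $n=3$ by~\cite{WangZahl.25}, and to our knowledge it is open in high dimensions. The proof below combines a tensor power argument with the projective correspondence between Kakeya and Nikodym problems used in~\cite{Tao.99}.

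\begin{proposition}\label{pr:kakeya}
Suppose that some Besicovitch set $K\subset\R^{n}$ has upper Minkowski dimension less than~$n$. Then there are $D\ge1$ and a set $E\subset\R^{D}$ of positive measure such that every point of $E$ is the tip of a needle disjoint from~$E$.
\end{proposition}

\begin{proof}
\textit{Step 1.} Replacing $K$ by a finite union of translates of a dilate, we may assume that there is a bounded map $\phi:[0,1]^{n-1}\to\R^{n-1}$ with
\[
  (\tau,\phi(v)+\tau v)\in K\quad\text{for all}\quad v\in[0,1]^{n-1},\ \tau\in[0,2].
\]
Fix $c\in(0,1)$ such that $K$ meets at most $\delta^{c-n}$ dyadic cubes of side $\delta$, for all small dyadic~$\delta$. Set $\gamma:=c/(5(n-1))$, and choose integers $M\ge3/\gamma$ and $J>4/c$ such that $D:=J(n-1)>2M$. In this proof, $C$ may depend on $K$ and on these parameters.

Call a dyadic interval of length $\delta$ bad if more than $\delta^{c/2-(n-1)}$ of the cubes meeting $K$ lie above it. There are at most $\delta^{c/2-1}$ bad intervals. Let $\tau_{1},\dots,\tau_{J}$ be independent and uniform on $\delta\Z\cap[0,1)$. For fixed $\tau\in[0,1]$, the probability that at least half of the points $\tau+\tau_{i}$ fall into bad intervals is at most $2^{J}\delta^{cJ/4}$. This event depends only on the dyadic interval containing~$\tau$. As $cJ/4>1$, a union bound shows that for small $\delta$ we can fix $\tau_{1},\dots,\tau_{J}$ such that it occurs for no $\tau\in[0,1]$. Define
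\[
  \phi_{\delta}(v_{1},\dots,v_{J}):=\big(\phi(v_{i})+\tau_{i}v_{i}\big)_{1\le i\le J}.
\]
Then $\phi_{\delta}:[0,1]^{D}\to\R^{D}$ is bounded uniformly in $\delta$. For small $\delta$ and every $\tau\in[0,1]$, the product set
\begin{equation}\label{eq:slice}
  \{\phi_{\delta}(v)+\tau v:\ v\in[0,1]^{D}\}
\end{equation}
is covered by at most $C\delta^{cJ/4-D}\le\delta^{(\gamma-1)D}$ cubes of side~$\delta$.

\medskip
\textit{Step 2.} Let $R_{j}:=2^{2^{j}}$ and $\rho_{j}:=R_{j}^{-M}$, and fix a large integer $j_{0}$. Put $\Delta_{j_{0}-1}:=1$ and $\Delta_{j}:=\rho_{j_{0}}\cdots\rho_{j}$, so that $\Delta_{j}\ge R_{j}^{-2M}$. Every $y\in[0,1)^{D}$ has an expansion $y=\sum_{j\ge j_{0}}\Delta_{j-1}y_{j}$ with digits $y_{j}\in\rho_{j}\Z^{D}\cap[0,1)^{D}$. We define
\[
  A(y):=\sum_{j\ge j_{0}}\Delta_{j-1}R_{j}\,\phi_{\rho_{j}}(y_{j})
\]
and note that $|A(y)|\le CR_{j_{0}}$, with $C$ independent of~$j_{0}$.

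Fix $j\ge j_{0}$ and $t\in[1/R_{j},1/R_{j-1}]$, and write
\[
  y+tA(y)=\sum_{i\ge j_{0}}\Delta_{i-1}\big(y_{i}+tR_{i}\,\phi_{\rho_{i}}(y_{i})\big).
\]
As $y$ varies, the sum over $i<j$ takes at most $\Delta_{j-1}^{-D}$ values. The term $i=j$ lies in the set~\eqref{eq:slice} for $\delta=\rho_{j}$ and $\tau=1/(tR_{j})$, dilated by $\Delta_{j-1}tR_{j}$. The sum over $i>j$ has norm at most $C\Delta_{j}R_{j}^{2}$. Hence the points $y+tA(y)$ are covered by $\Delta_{j}^{-D}\rho_{j}^{\gamma D}$ balls of radius $C\Delta_{j}R_{j}^{2}$.

Now let $t$ run through a $\Delta_{j}$-net of $[1/R_{j},1/R_{j-1}]$ with at most $2/\Delta_{j}$ points. Changing $t$ by $\Delta_{j}$ moves $y+tA(y)$ by at most $C\Delta_{j}R_{j}$, and we have $t^{4M}\le R_{j}^{-2M}\le\Delta_{j}$. Consequently, the union $G_{j}$ of the open balls $B(y+tA(y),t^{4M})$ over all $y\in[0,1)^{D}$ and $t\in[1/R_{j},1/R_{j-1}]$ satisfies
\[
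  |G_{j}|\le C\Delta_{j}^{-1}R_{j}^{2D}\rho_{j}^{\gamma D}\le CR_{j}^{2M+2D-\gamma MD}\le CR_{j}^{2M-D}\le C/R_{j}.
\]
For large $j_{0}$, it follows that $E:=[0,1)^{D}\setminus\bigcup_{j\ge j_{0}}G_{j}$ has positive measure. If $y\in E$, then $A(y)\ne0$, and the balls $B(y+tA(y),t^{4M})$ miss $E$ for all small $t>0$. Their union contains a needle with tip $y$, direction $A(y)/|A(y)|$ and exponent $q=4M+1$.
\end{proof}

\end{document}
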